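\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}\newcommand{\A}{\mathbf A}\newcommand{\fin}{\mathrm{fin}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\disc}{\operatorname{disc}}\newcommand{\pr}{\operatorname{pr}}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fe}{\mathfrak e}
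\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}\newcommand{\cW}{\mathcal W}\newcommand{\cC}{\mathcal C}

\title{Cycle integrals over cubic tori and modular forms on $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F27, Secondary 11F30, 11F67, 11F75}

\begin{document}

\begin{abstract}
We prove that the integrals of a cuspidal cohomology class of $\PGL_3$ over the flat surfaces attached to totally real cubic rings are the Fourier coefficients of a quaternionic cusp form on $G_2$. This is the cubic counterpart of Shintani's theorem on closed geodesics. The lift exists for every level and every coefficient system, respects Hecke operators, and is non-zero on every cohomological representation which is not self-dual.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

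Periods of automorphic forms over geodesic cycles often reappear as Fourier coefficients of automorphic forms on another group. The first example is due to Shintani \cite{Shi75}. He integrates an elliptic cusp form over the closed geodesics attached to ideal classes of real quadratic orders, and obtains the Fourier coefficients of a cusp form of half-integral weight. Kudla and Millson \cite{KM90} extend this to special cycles for orthogonal and unitary groups, and Funke and Millson \cite{FM06} allow local coefficients. The subject of this article is the corresponding problem for cubic orders.

An ideal class of a totally real cubic order defines a flat $2$-torus in $\SL_3(\Z)\backslash\SL_3(\R)/\SO(3)$; see \cite{ELMV11} for the distribution of these tori. The cuspidal cohomology of $\GL_3$ starts in degree $2$, so a cuspidal class can be integrated over them. A maximal torus of $\PGL_3$ is not a spherical subgroup, and these cycles are not covered by \cite{KM90}. On the other hand, Gan, Gross and Savin \cite{GGS02} show that the Fourier coefficients of modular forms on the split group $G_2$ are indexed by totally real cubic rings. One is thus led to ask whether the cubic cycle integrals are the coefficients of a modular form on $G_2$.

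As far as we know, this question has been open. Fourier coefficients of theta lifts to $G_2$ have been computed when the source group is compact at infinity, in which case they are finite sums \cite{GrS98,GGS02,Pol22,BHLS}. For cycles of positive dimension an archimedean integral intervenes. For instance, the results of Cauchi, Lemma and Rodrigues Jacinto \cite{CLR25} on $G_2$ and cycles in Siegel sixfolds assume that such an integral does not vanish. The theta lift from $\PGL_3$ to $G_2$ is studied by Ginzburg, Rallis and Soudry \cite{GRS97b} and by Gan and Savin \cite{GS03}. Its global non-vanishing is known through the Whittaker coefficient, but that coefficient is zero on modular forms. We answer the question affirmatively by constructing an explicit archimedean vector.

To state the result, let $H=\PGL_3$ over $\Q$, let $V$ be its representation of highest weight $(k,0,-k)$, and let $\fa$ be the space of real diagonal matrices of trace zero. These $V$ are the only coefficient systems which can carry cuspidal cohomology. Let $\eta$ be a cuspidal class of degree $2$ and level $U\subset H(\A_\fin)$, with coefficients in $V^\vee$. Let $\Omega$ be the cone of non-zero decomposable vectors in $\bigwedge^3(\Q^2\otimes\Q^3)$. A point $w\in\Omega$ is a pair $(A_1,A_2)$ of $3\times3$ matrices modulo right multiplication by $\SL_3$, and it defines the binary cubic form
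\[
 f_w(x)=\det(x_1A_1+x_2A_2).
\]
Such pairs parametrize ideal classes of cubic rings \cite{Bha04}. If $\disc f_w>0$, the stabilizer of $w$ in $H$ is a maximal torus which splits over $\R$, and it determines a flat $\cF_w$ in the symmetric space. For a rational cubic form $f$ of positive discriminant we put
\[
 I_f(\eta,\xi)=\sum_{(w,h):\ f_w=f}\widehat\xi(w\cdot h)\int_{\Gamma_{w,h}\backslash\cF_w\times\{h\}}\eta\ \in(\Sym^k\fa_\C)^\vee .
\]
The sum is finite and runs over $H(\Q)$-orbits of pairs with $w\in\Omega(\Q)$ and $h\in H(\A_\fin)/U$. The weight $\widehat\xi$ comes from a $U$-fixed vector $\xi$ in the finite part of the minimal representation of $E_6$. At almost all primes it is the divisor sum of the content of $w$. At the remaining primes it may be any $U$-invariant locally constant function with compact support. See Section \ref{sec:flats} for details.

\begin{thm}[$=$ Theorem \ref{thm:main}]\label{thm:intro}
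There is a quaternionic cusp form $F=F(\eta,\xi)$ on $G_2$ of weight $\tau_k=\Sym^{k+2}\boxtimes\Sym^k$ with the following properties.
\begin{enumerate}
\item For $g\in G_2(\R)$, its Fourier coefficient at $f$ is
\[
 F_f(g)=\begin{cases}I_f(\eta,\xi)\circ\cW_f(g)&\text{if }\disc f>0,\\ 0&\text{if }\disc f<0.\end{cases}
\]
The map $\cW_f(g)\colon\tau_k\to\Sym^k\fa_\C$ is independent of $\eta$ and $\xi$, and it is surjective for suitable $g$.
\item If $k=0$, then $F$ is a modular form of weight one in the sense of \cite{Pol20}. Its numerical Fourier coefficients are $a_F(f)=C_1I_f(\eta,\xi)$, where $C_1\neq0$ is an absolute constant.
\item If $\eta$ belongs to the cuspidal representation $\pi$, then $F$ is a Hecke eigenform outside a finite set $S$, with standard $L$-function $\zeta^S(s)L^S(s,\pi)L^S(s,\pi^\vee)$.
\end{enumerate}
\end{thm}

The cycles are summed over class groups, so it is not formal that the lift is non-zero. We prove the following criterion.

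\begin{thm}[$=$ Theorem \ref{thm:nonzero}]\label{thm:intro2}
Let $\pi$ be a cohomological cuspidal representation of $H(\A)$. Suppose that $L(s,\pi_p)$ has no pole at $s=0$ for some prime $p$. Then $F(\eta,\xi)\neq0$ for some $\eta$ belonging to $\pi$ and some $\xi$. The hypothesis holds whenever $\pi$ is not self-dual.
\end{thm}

In particular, each non-self-dual $\pi$ with $k=0$, such as those found in \cite{AGG84}, gives a non-zero cusp form of weight one on $G_2$ whose coefficients are integers in the field of rationality of $\pi$ (Corollary \ref{cor:alg}).

The proof follows the plan of Kudla and Millson: we construct a closed theta kernel and contract its Fourier coefficients onto the cycles. The main point is to find the kernel. The quadratic relations in the Joseph ideal produce two commuting symmetric $3\times3$ matrices $Q_1,Q_2$ whose entries are operators on the minimal representation. Applying $Q_1\wedge Q_2$ to the spherical vector gives a relative Lie algebra cycle. General coefficients are reached by multiplying this cycle by a polynomial, a device also used in \cite{FM06} and \cite[Section 5.3]{HN}. For Theorem \ref{thm:intro2} we pair $\eta$ with an Eisenstein class of $\GL_2$, as Mahnkopf does in \cite{Mah00}. There we use the evaluation of the archimedean cup product by Hara and Namikawa \cite{HN}, which rests on \cite{HIM22}.

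Section \ref{sec:not} fixes notation. Section \ref{sec:models} describes the groups and lists the facts that we quote on the minimal representation. Section \ref{sec:forms} defines the cusp forms and the cycles. We construct the lift in Section \ref{sec:kernel} and treat the archimedean integral in Section \ref{sec:arch}. The theorems are proved in Section \ref{sec:eval}. Two local computations are postponed to Appendices \ref{app:A} and \ref{app:B}.

\section{Notation}\label{sec:not}

We write $\A=\R\times\A_\fin$ for the ad\`eles of $\Q$, and $[G]=G(\Q)\backslash G(\A)$ for an algebraic group $G$. Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$. Automorphic $L$-functions are complete and unitarily normalized, and a superscript lists omitted places. Vectors are columns, and $\varepsilon=(1,i)^{\mathrm t}\in\C^2$. In estimates, $c$ and $C$ denote positive constants which may change from line to line. An integral over a quotient by a discrete group with torsion is computed on a torsion-free subgroup of finite index and divided by the index.

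\section{Models of groups and representations}\label{sec:models}

This section gives coordinates on the dual pair $G_2\times\PGL_3$ and collects what we need on the minimal representation.

\subsection{The dual pair}

Let $\widetilde G$ be the split adjoint group of type $E_6$ over $\Q$, with Lie algebra $\fe$. The highest root defines a grading $\fe=\bigoplus_{|j|\le2}\fe_j$ and a parabolic subgroup $\widetilde M\widetilde N$. Here $\widetilde N$ is a Heisenberg group with center $Z$, and
\[
 W:=\widetilde N/Z=\fe_1=\textstyle\bigwedge^3\Q^6,\qquad \widetilde M=(\GL_1\times\GL_6)/\{(z^{-3},z)\}.
\]
The element $(t,m)$ acts on $W$ by $t\bigwedge^3m$ and on $Z$ by $\nu(t,m)=t^2\det m$. We take a Chevalley basis which agrees, up to sign, with the standard bases of $\mathfrak{sl}_6$ and $W$. Let $(\ ,\ )$ be the standard inner product on $W$ and $\|\cdot\|$ its norm. Define a right action by $(w\cdot m,y)=(w,my)$, and put $\psi_w(n)=\psi((w,nZ))$ for $n\in\widetilde N$. The non-zero decomposable vectors form one $\widetilde M$-orbit $\Omega$.

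Write $\Q^6=\Q^2\otimes\Q^3$, and embed $H=\PGL_3$ and $M=\GL_2$ in $\widetilde M$ by
\[
 h\mapsto(\det h^{-1},1\otimes h),\qquad m\mapsto(\det m^{-1},m\otimes1).
\]
Then $\nu(h)=1$ and $\nu(m)=\det m$. The connected centralizer $G$ of $H$ is split of type $G_2$. Its Heisenberg parabolic subgroup is $MN$, where $N=\widetilde N\cap G$ contains $Z$. The space $N/Z=W^H$ is spanned by the vectors
\[
 x^{(3)}=(x\otimes e_1)\wedge(x\otimes e_2)\wedge(x\otimes e_3)\qquad(x\in\Q^2).
\]
A linear form on $W^H$ is therefore a binary cubic form $f$, and it gives a character $\psi_f$ of $N$. The restriction of $\psi_w$ to $N$ is $\psi_{f_w}$, where $f_w(x)=(w,x^{(3)})$. The induced action of $M$ is $(f\cdot m)(x)=\det(m)^{-1}f(mx)$.

Finally $\fe=\fg\oplus\fh\oplus(V_7\otimes\fh)$, where $V_7$ is the $7$-dimensional representation of $G$. We regard its elements as $H$-equivariant maps $\fh\to\fe$.

\subsection{Compact subgroups}

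The Chevalley involution $\vartheta$ is a Cartan involution of $\fe_\R$. On $\mathfrak{sl}_6$ it is minus the transpose, so it preserves $\fh$ and $\fg$. Let $\widetilde K$, $K$ and $\SO(3)$ be the resulting maximal compact subgroups of $\widetilde G(\R)$, $G(\R)$ and $H(\R)$. Write $\fh_\R=\mathfrak{so}_3\oplus\fs$, where $\fs$ consists of the symmetric matrices of trace zero and carries the trace form. We fix an orientation of the diagonal subspace $\fa\subset\fs$.

We have $K=(\SU(2)_l\times\SU(2)_s)/\{\pm1\}$, where the two factors belong to a long and a short root, and $V_{7,\C}=(\C^2\boxtimes\C^2)\oplus(1\boxtimes\Sym^2)$. Choose a maximal torus of $K$ containing $\SO(2)\subset M(\R)$. Let $(J_+,J_0,J_-)$ be a corresponding standard $\mathfrak{sl}_2$-triple for $\SU(2)_l$. For $X\in\fh_\C$ put
\[
 y(X)=\tfrac12(\bar\varepsilon\bar\varepsilon^{\,\mathrm t}\otimes X)\,\varepsilon^{(3)}\in W_\C,\qquad
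 Y_1(X)=\varepsilon\varepsilon^{\mathrm t}\otimes X,\qquad Y_2(X)=y(X)+\vartheta y(\vartheta X),
\]
where $\mathfrak{sl}_6$ acts on $W$ by derivations.

\begin{lem}\label{lem:Y}
For a suitable sign of $J_0$, the maps $Y_1,Y_2$ form a basis of the subspace of $V_{7,\C}$ on which $J_0=1$. Both send $\mathfrak{so}_3$ into $\operatorname{Lie}(\widetilde K)_\C$.
\end{lem}

\begin{proof}
The involution $Y\mapsto\vartheta Y\vartheta$ of $V_7$ commutes with $K$. The space $V_7$ is the sum of $\{X\mapsto s\otimes X\mid s\in\mathfrak{sl}_2\}$ and two planes. These planes consist of maps into $\fe_{1}$ and $\fe_{-1}$, and the involution exchanges them. So its fixed space has dimension $4$ and equals $\C^2\boxtimes\C^2$. It contains $Y_1$ and $Y_2$, which gives the second assertion.

The weights of $\SO(2)$ are $\pm2,\pm1$ on the fixed space and $0,\pm1$ on $1\boxtimes\Sym^2$. Hence they are $\pm\frac12$ on the standard representation of $\SU(2)_s$ and $\pm\frac32$ on that of $\SU(2)_l$. If $\varepsilon$ has weight $1$, then $Y_1$ and $Y_2$ have weights $\frac32+\frac12$ and $\frac32-\frac12$. This gives the first assertion.
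\end{proof}

We fix this sign, and write $\fe(j)$ for the $j$-eigenspace of $J_0$ in $\fe_\C$. All long root triples of $\fg_\C$ are conjugate under $G(\C)$, so this grading is conjugate to $(\fe_j)_j$. Thus $\fe(2)=\C J_+$, and under $\SU(2)_s\times H$ we have
\begin{equation}\label{eq:e1}
 \fe(1)=\Sym^3\C^2\oplus(\C^2\otimes\fh_\C),\qquad \C^2\otimes\fh_\C=Y_1(\fh_\C)\oplus Y_2(\fh_\C).
\end{equation}

\subsection{The minimal representation}

Let $\Pi=\Pi_\infty\otimes\Pi_\fin$ be the everywhere spherical minimal representation of $\widetilde G(\A)$, and let $\theta$ be its automorphic realization \cite{GRS97a,GRS97b}. We work with $\widetilde K$-finite vectors, and $\xi^0\in\Pi_\infty$ is a spherical vector. We quote the following facts.

\begin{itemize}
\item[(M1)] The annihilator of $\Pi_\infty$ is the Joseph ideal. Its associated graded ideal is the ideal of the minimal nilpotent orbit $\mathcal O$. Its infinitesimal character is $\rho-\varpi_4$, where $\varpi_4$ is the fundamental weight of the branch node \cite{GS04,GS05}.
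\item[(M2)] The constant term of $\theta(\cdot)$ along $Z$ is the sum of its constant term along $\widetilde N$ and its $\psi_w$-coefficients $\theta(\cdot)_w$ for $w\in\Omega(\Q)$. The latter are not identically zero \cite{GRS97a,GS05}.
\item[(M3)] For each prime $p$ there is a linear map $\xi\mapsto\widehat\xi$ from $\Pi_p$ to the locally constant functions on $\Omega(\Q_p)$ with bounded support, such that
\[
 (nm\xi)^\wedge(w)=\psi_w(n)|\nu(m)|^2\,\widehat\xi(w\cdot m)\qquad(n\in\widetilde N(\Q_p),\ m\in\widetilde M(\Q_p)).
\]
Its image contains $C_c^\infty(\Omega(\Q_p))$, and $\xi\mapsto\widehat\xi(w)$ spans $\operatorname{Hom}_{\widetilde N}(\Pi_p,\psi_w)$. For the spherical vector, $\widehat\xi(w)=1+p+\dots+p^j$ if $w$ is $p^j$ times a primitive integral vector with $j\ge0$, and $\widehat\xi(w)=0$ otherwise \cite[Section 6]{MS97}, \cite{KP04}.
\item[(M4)] The center of $U(\fg_\C)$ acts on $\Pi_\infty$ through the center of $U(\fh_\C)$ \cite{HPS96,Li99}. For almost all $p$, the spherical Hecke algebra of $G$ acts on $\Pi_p^{G(\Z_p)\times H(\Z_p)}$ through that of $H$ \cite{SW15}. Both homomorphisms are induced by the inclusion $\SL_3(\C)\subset G_2(\C)$ of dual groups.
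\end{itemize}

For $\xi\in\Pi_\fin$ we define $\widehat\xi$ on $\Omega(\A_\fin)$ by taking tensor products. For $w\in\Omega(\R)$ define a function on $\widetilde G(\R)=\widetilde N(\R)\widetilde M(\R)\widetilde K$ by
\begin{equation}\label{eq:B}
 \cB_w(nm\kappa)=\psi_w(n)\,\nu(m)^2\,\frac{e^{-2\pi\|w\cdot m\|}}{\|w\cdot m\|}.
\end{equation}
It satisfies $\cB_w(mg)=\nu(m)^2\cB_{w\cdot m}(g)$.

\begin{lem}\label{lem:sph}
After scaling $\theta$, we have $\theta(\xi^0\otimes\xi)_w(g)=\cB_w(g)\widehat\xi(w)$ for all $w\in\Omega(\Q)$, $\xi\in\Pi_\fin$ and $g\in\widetilde G(\R)$.
\end{lem}

This is a limiting case of the formula in \cite{KPW02}; a proof is given in Appendix \ref{app:A}. It follows that for $D\in U(\fe_\C)$ the right derivative $D\cB_w$ depends only on $D\xi^0$. This holds first for rational $w$, and then for all $w\in\Omega(\R)$ by left translation. We denote this derivative by $\cB_w(D\xi^0;\,\cdot\,)$.

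\section{Cusp forms and cycles}\label{sec:forms}

We now define the two sides of the identity in Theorem \ref{thm:intro}.

\subsection{Cuspidal cohomology of $\PGL_3$}

Fix $k\geq 0$, and let $\pr\colon\Sym^k\fh_\C\to V$ be the projection onto the irreducible component of highest weight $(k,0,-k)$. Let $T\subset H$ be the diagonal torus.

\begin{lem}\label{lem:zero}
The map $\pr$ restricts to an isomorphism $\Sym^k\fa_\C\to V^T$.
\end{lem}

\begin{proof}
The space $V^\vee$ contains the polynomials $X\mapsto\tr(Xn)^k$ for $n$ nilpotent of rank one. Every non-zero element of $\fa_\C$ is the diagonal of such an $n$. So these polynomials restrict to a spanning set of $(\Sym^k\fa_\C)^\vee$, and the map is injective. Both spaces have dimension $k+1$.
\end{proof}

We identify these two spaces. Let $\cX=H(\R)/\SO(3)$, with base point $o$. For an open compact subgroup $U\subset H(\A_\fin)$ put $\cY_U=H(\Q)\backslash(\cX\times H(\A_\fin)/U)$. By \cite[II, Proposition 3.1]{BW80},
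\[
 H^2_{\rm cusp}(\cY_U,V^\vee)=\bigoplus_\pi\operatorname{Hom}_{\SO(3)}\bigl(\textstyle\bigwedge^2\fs\otimes V,\ \pi^U\bigr),
\]
where $\pi$ runs over the cuspidal representations with the infinitesimal character of $V$. An element $\eta$ of the right side is a closed $H(\Q)$-equivariant $2$-form with values in $V^\vee$. At $(h_\infty o,h_\fin)$ its value on $h_\infty(a\wedge a'\otimes v)$ is $\eta(a\wedge a'\otimes v)(h_\infty h_\fin)$. For $v\in V$ we write $\eta[v]$ for the scalar $2$-form obtained by evaluating at the constant section $v$. Norms of forms with values in $V$ or $V^\vee$ refer to an $H(\R)$-invariant metric on the flat bundle.

\subsection{Flats attached to binary cubic forms}\label{sec:flats}

Let $f$ be a cubic form with $\disc f\ne0$ over a field $E\subset\R$, and put $\Omega_f=\{w\in\Omega\mid f_w=f\}$. If $w$ is the wedge product of the columns of the $6\times3$ matrix with blocks $A_1,A_2$, then $f_w(x)=\det(x_1A_1+x_2A_2)$. After a rational rotation of the variables we may assume $f(1,0)\ne0$. Then $w\mapsto A_2A_1^{-1}$ identifies $\Omega_f$ with the set of matrices having a given separable characteristic polynomial, and $h$ acts through conjugation by $h^{\mathrm t}$. Hence $\Omega_f$ is closed in $W$, the set $\Omega_f(E)$ is one $H(E)$-orbit, and each stabilizer $T_w$ is a maximal torus.

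We choose a base point $w_f\in\Omega_f(\R)$. If $\disc f>0$, write $f(x)=\prod_{j=1}^3l_j^{\mathrm t}x$ with $l_j\in\R^2$. Fix an order of the factors for which $\prod_{i<j}\det(l_i,l_j)>0$, and put
\[
 w_f=(l_1\otimes e_1)\wedge(l_2\otimes e_2)\wedge(l_3\otimes e_3).
\]
Its stabilizer is $T$. If $\disc f<0$, choose $w_f$ so that $A_2A_1^{-1}$ is a normal matrix. In both cases
\[
 T_{w_f}(\R)=T_c\times\exp\fa_f,\qquad T_c\subset\SO(3),\qquad \fa_f=\fs^{T_c}.
\]
In the first case $T_c$ has order $4$ and $\fa_f=\fa$. In the second case $T_c$ is a circle and $\fa_f$ is a line. Let $\fb$ be the orthogonal complement of $\fa_f$ in $\fs$, and put $\cF=\exp(\fa_f)o$.

Now let $f$ be rational. For $w\in\Omega_f(\Q)$ and $h\in H(\A_\fin)$, choose $h_w\in H(\R)$ with $w\cdot h_w=w_f$, and put
\[
 \cF_w=h_w\cF,\qquad\Gamma_{w,h}=T_w(\Q)\cap hUh^{-1}.
\]
Every cusp form $\phi$ on $H(\A)$ satisfies
\begin{equation}\label{eq:decay}
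 |\phi(h_wt\exp(b)h)|\le Ce^{C|b|-|t|}\qquad(t\in\exp\fa_f,\ b\in\fb),
\end{equation}
where $|t|$ is the distance between the images of $h_wo$ and $h_wto$ in $\Gamma_{w,h}\backslash\cF_w$. Indeed, by the unit theorem this quotient is compact modulo the $\Q$-split part of $T_w$. The eigenspaces of that part are rational. So the unimodular lattice attached to $h_wth$ has a non-zero vector of length $O(e^{-c|t|})$. The factor $\exp b$ changes lengths by at most $e^{|b|}$, and a cusp form is dominated by every positive power of the length of the shortest vector.

For $\disc f>0$, $\xi\in\Pi_\fin^U$ and $\mu\in\Sym^k\fa_\C$ we define
\begin{equation}\label{eq:I}
 I_f(\eta,\xi)(\mu)=\sum_{(w,h)}\widehat\xi(w\cdot h)\int_{\Gamma_{w,h}\backslash\cF_w\times\{h\}}\eta[h_w\mu].
\end{equation}
Here $(w,h)$ runs over $\Omega_f(\Q)\times H(\A_\fin)/U$ modulo $(w,h)\sim(w\cdot\gamma^{-1},\gamma h)$ for $\gamma\in H(\Q)$, and $\cF_w$ is oriented by $\fa$. Neither the orientation nor $h_w\mu$ depends on the choice of $h_w$. The integrals converge by \eqref{eq:decay}, and their domains are compact if $f$ is irreducible.

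The sum is finite. Indeed, $h$ may be taken in a finite set, and for each $h$ the support condition in (M3) confines $w$ to a lattice. An arithmetic group has finitely many orbits on the lattice points of the closed orbit $\Omega_f$ \cite[Theorem 6.9]{BHC62}.

\subsection{Quaternionic cusp forms on $G_2$}

Let $\tau_k=\Sym^{k+2}\boxtimes\Sym^k$, a representation of $K$, and let $\mathfrak p=\C^2\boxtimes\Sym^3$ be the complexified non-compact part of $\fg$. A \emph{quaternionic cusp form of weight $\tau_k$} is a $K$-map $u\mapsto F_u$ from $\tau_k$ to the cusp forms on $G(\A)$ which satisfies Schmid's equation. This equation says that the span of the functions $XF_u$, for $X\in\mathfrak p$ and $u\in\tau_k$, contains no copy of the representation $\Sym^{k+1}$ of $\SU(2)_l$. The Fourier coefficients of $F$ are the $\tau_k^\vee$-valued functions
\[
 F_f(g)(u)=\int_{[N]}F_u(ng)\psi_f(n)^{-1}\,dn .
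\]

For $k=0$ these are the cuspidal modular forms of weight one of Pollack \cite{Pol20}. His main theorem says that, for $\disc f>0$, the function $F_f$ on $G(\R)$ is determined by one number $a_F(f)$. If $u_0\in\tau_0$ is a fixed highest weight vector, then
\begin{equation}\label{eq:Pol}
 F_f(m)(u_0)=a_F(f)\det(m)\,|\det m|\,\frac{\alpha}{|\alpha|}K_1(2\pi|\alpha|),\qquad\alpha=(f\cdot m)(\varepsilon),
\end{equation}
for $m\in M(\R)$, where $K_1$ is the $K$-Bessel function. All other $F_f$ vanish.

\section{An explicit theta kernel}\label{sec:kernel}

We first derive two relations in $\Pi_\infty$. They give a relative Lie algebra cycle, which we then use as the kernel of the lift.

\subsection{Two quadratic relations}

Let $\{X_j\}$ and $\{X^j\}$ be dual bases of $\fh$ for the trace form.

\begin{lem}\label{lem:quad}
There is a constant $c_0$ such that the following identities hold on $\Pi_\infty$, for $i=1,2$ and $X\in\fh_\C$:
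\begin{align}
 \sum_jX^j\,Y_i(X_j)&=0,\label{eq:rel1}\\
 \sum_jY_1([X,X^j])\,Y_2(X_j)&=c_0J_+X.\label{eq:rel2}
\end{align}
\end{lem}

\begin{proof}
Regard elements of $\fe_\C$ as linear functions on $\fe_\C$ through the Killing form. We first prove both identities for functions on $\mathcal O$. The points
\[
 x=t\exp(\operatorname{ad}(y+sJ_+))J_-\qquad(t\in\C^\times,\ s\in\C,\ y\in\fe(1))
\]
are dense in $\mathcal O$. The components of $x$ in degrees $-2,-1,0$ are $tJ_-$, $t[y,J_-]$ and $t(\frac12[y,[y,J_-]]+sJ_0)$. Hence $J_+(x)$ is a fixed non-zero multiple of $t$, and
\[
 Y_i(X)(x)=t\tr(XB_i),\qquad X(x)=t\tr(X\gamma(y)).
\]
Here $B_1,B_2\in\fh_\C$ are linear coordinates of the component of $y$ in $\C^2\otimes\fh_\C$. The map $\gamma\colon\fe(1)\to\fh_\C$ is quadratic, $H$-equivariant and $\SU(2)_s$-invariant. By \eqref{eq:e1} such maps correspond to $\operatorname{Hom}_H(\bigwedge^2\fh_\C,\fh_\C)$, which is a line. So $\gamma(y)=c'[B_1,B_2]$, and $c'\ne0$ because $\mathcal O$ spans $\fe_\C$. At $x$, the left side of \eqref{eq:rel1} is now $c't^2\tr([B_1,B_2]B_i)=0$. The left side of \eqref{eq:rel2} is $t^2\tr(X[B_2,B_1])$, a fixed multiple of $J_+(x)X(x)$.

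By (M1), the symmetrization of a quadric vanishing on $\mathcal O$ acts on $\Pi_\infty$ as a unique element of $\fe_\C\oplus\C$. This element depends equivariantly on the quadric. The constituents of $\Sym^2\fe_\C$ have dimensions $1$, $650$ and $2430$, so it is a scalar. It is zero for our two quadrics, since their $J_0$-weights are $1$ and $2$.

It remains to see that the order of the factors does not matter. We have $\sum_j[X^j,Y_i(X_j)]=Y_i(\sum_j[X^j,X_j])=0$ and $[J_+,X]=0$. The sum $\sum_j[Y_1([X,X^j]),Y_2(X_j)]$ is an $H$-invariant linear function of $X$ with values in $\C J_+$, so it is zero as well.
\end{proof}

\subsection{Construction of the cycle}

Commutators of elements of $\fe(1)$ lie in $\C J_+$, and $J_+$ commutes with $\fe(1)$ and kills $\xi^0$. So $D\mapsto D\xi^0$ is well defined on the symmetric algebra of $\fe(1)$, and its kernel is an ideal. Let $R$ be the quotient ring, which we view as a subspace of $\Pi_\infty$. By Lemma \ref{lem:Y}, the elements of $Y_i(\mathfrak{so}_3)$ vanish in $R$. For an orthonormal basis $\{a_j\}$ of $\fs$ put
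\[
 Q_i=\sum_ja_j\otimes Y_i(a_j)\in\fs\otimes R\qquad(i=1,2).
\]
These are symmetric matrices with entries in $R$.

Apply \eqref{eq:rel2} to $\xi^0$, with $X\in\mathfrak{so}_3$. This gives $\tr(X[Q_2,Q_1])=0$. Since $[Q_2,Q_1]$ is skew-symmetric, it is zero. Next apply \eqref{eq:rel1} to an element of $R$. The terms coming from $\mathfrak{so}_3$ vanish. We obtain
\begin{equation}\label{eq:comm}
 [Q_1,Q_2]=0,\qquad\sum_ja_j\cdot(Y_i(a_j)r)=0\quad(r\in R),
\end{equation}
where the dot is the action of $\fh$ on $\Pi_\infty$.

Identify the top $J_0$-weight space $\tau_k^+$ of $\tau_k$ with $\Sym^k(\C Y_1\oplus\C Y_2)$, that is, with binary forms $P$ of degree $k$. We set
\begin{equation}\label{eq:c}
 \mathbf c(P)=(Q_1\wedge Q_2)\otimes\pr P(Q_1,Q_2)\ \in\ \bigl(\textstyle\bigwedge^2\fs\otimes V\otimes\Pi_\infty\bigr)^{\SO(3)} .
\end{equation}
This element has $J_0$-weight $k+2$, is killed by $J_+$, and depends $\SU(2)_s$-equivariantly on $P$. Hence $\mathbf c$ extends uniquely to a $K$-map on $\tau_k$. For $k=0$ we take $u_0=1$ in \eqref{eq:Pol}.

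Let $\partial(a\wedge a'\otimes z)=a'\otimes az-a\otimes a'z$, for $z\in V\otimes\Pi_\infty$, be the boundary map of relative Lie algebra homology.

\begin{prop}\label{prop:cycle}
We have $\partial\mathbf c(u)=0$ for every $u\in\tau_k$.
\end{prop}

\begin{proof}
Since $\partial$ commutes with $K$, we may take $u=P\in\tau_k^+$. It suffices to show that $\sum_ja_j\cdot(Y_i(a_j)z)=0$ for $z=r\pr P(Q_1,Q_2)$ with $r\in R$. The action of $a_j$ on $V$ contributes $r\pr(\operatorname{ad}(Q_i)P(Q_1,Q_2))$, which vanishes by the first identity in \eqref{eq:comm}. The action on $\Pi_\infty$ contributes zero by the second.
\end{proof}

\subsection{The lift}

Write $\mathbf c(u)=\sum_j\lambda_j\otimes\mathbf c_j(u)$, where $\{\lambda_j\}$ is a basis of $\bigwedge^2\fs\otimes V$. For $\eta\in H^2_{\rm cusp}(\cY_U,V^\vee)$ and $\xi\in\Pi_\fin^U$ define $F=F(\eta,\xi)$ by
\begin{equation}\label{eq:F}
 F_u(g)=\int_{[H]}\sum_j\theta(\mathbf c_j(u)\otimes\xi)(gh)\,\eta(\lambda_j)(h)\,dh .
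\end{equation}
The measure induces the Riemannian volume on $\cX$ and gives volume $1$ to $\SO(3)$ and $U$. The integral converges and has moderate growth in $g$, because $\eta$ is rapidly decreasing.

\begin{prop}\label{prop:lift}
The map $F$ is a quaternionic cusp form of weight $\tau_k$. If $\eta$ belongs to $\pi$, then for almost all $p$ it is a Hecke eigenform whose Satake parameter is the image of that of $\pi_p$ in $G_2(\C)$.
\end{prop}

\begin{proof}
We may assume that $\eta$ belongs to $\pi$. By (M4) each $F_u$ is an automorphic form with the stated Hecke eigenvalues. Its infinitesimal character is the image of $(k+1,0,-k-1)$, which is $k+1$ times a short root of $\fg$.

Suppose that $F_u$ is not cuspidal. Then almost all of its Satake parameters come from a cuspidal representation of a proper Levi subgroup, which is $\GL_2$ or a torus. On a Levi subgroup $\GL_2(\C)$ of $G_2(\C)$, the $7$-dimensional representation is
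\[
 \mathrm{std}\oplus\mathrm{std}^\vee\oplus\mathrm{Ad}\qquad\text{or}\qquad\mathrm{std}\oplus\mathrm{std}^\vee\oplus\det\oplus\det{}^{-1}\oplus1 .
\]
By \cite{GJ78}, the isobaric sum $\pi\boxplus\pi^\vee\boxplus1$ would agree at almost all places with an isobaric sum having at most one cuspidal summand of degree $3$. This contradicts \cite[Theorem 4.4]{JS81}.

We prove Schmid's equation by the usual Casimir computation. Write weights as pairs $(x,y)$ of eigenvalues of the coroots of $\SU(2)_l$ and $\SU(2)_s$. Scale the invariant form so that $|(x,y)|^2=x^2+y^2/3$. Then a short root has squared length $4/3$, and the half sum of positive roots is $(3,1)$. The roots of $\mathfrak p$ are $(\pm1,\pm1)$ and $(\pm1,\pm3)$.

Let $v=F_u$ with $u\in\tau_k^+$, and assume $\|v\|=1$ in $L^2([G])$. Let $Z_1,\dots,Z_4$ be orthonormal root vectors in $\mathfrak p$ of $J_0$-weight $1$. Put $N_+=\sum\|Z_jv\|^2$ and $N_-=\sum\|\bar Z_jv\|^2$. The difference of the Casimir operators of $K$ and $G$ gives
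\[
 N_++N_-=(k+2)(k+4)+\tfrac13k(k+2)-\tfrac43(k+1)^2+\tfrac{28}3=4k+16 .
\]
The roots of the $Z_j$ add up to $(4,0)$, so $\sum[Z_j,\bar Z_j]=4J_0$ and $N_+-N_-=4(k+2)$. Hence $N_+=4(k+3)$ and $N_-=4$.

The elements $Z_j'=[J_-,Z_j]$ form an orthonormal basis of the span of the $\bar Z_j$, so $N_-=\sum\|Z_j'v\|^2$. Since $J_+Z_j'v=Z_jv$, the $\Sym^{k+3}$-component of $Z_j'v$ is $J_-Z_jv/(k+3)$. It has squared norm $\|Z_jv\|^2/(k+3)$. So the squared norms of the $\Sym^{k+1}$-components of the $Z_j'v$ add up to $N_--N_+/(k+3)=0$. As $u$ and $j$ vary, these components generate the $\Sym^{k+1}$-isotypic part of $\mathfrak pF$. That part is therefore zero.
\end{proof}

\section{The archimedean integral}\label{sec:arch}

In this section $f$ is a real cubic form with $\disc f\neq0$, and $w=w_f$. We show that integration against the $w$-th coefficient of the kernel reduces to integration over $\cF$.

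\subsection{Estimates}

Put $S_{w'}(nm\kappa)=2\pi i(w',nZ)-2\pi\|w'\cdot m\|$ for $w'\in\Omega(\R)$. Let $\sigma_{w'}\in\fe_\C^\vee$ be its differential at the identity. Let $D\in U(\fe_\C)$ have degree $d$, and write $\sigma_{w'}(D)$ for the value of its principal symbol at $\sigma_{w'}$. The function $S_{w'}$ is homogeneous of degree one in $w'$, and the unit sphere of $\Omega(\R)$ is compact. Differentiating \eqref{eq:B} therefore gives
\begin{equation}\label{eq:symbol}
 \cB_{w'}(D\xi^0;1)=\frac{e^{-2\pi\|w'\|}}{\|w'\|}\bigl(\sigma_{w'}(D)+O(\|w'\|^{d-1})\bigr),
\end{equation}
uniformly for $\|w'\|$ bounded below.

\begin{lem}\label{lem:KN}
The function $b\mapsto\|w\cdot\exp b\|$ on $\fb$ attains its minimum only at $b=0$, and this minimum is non-degenerate. For $|b|\ge1$ we have $\|w\cdot\exp b\|\ge\|w\|e^{c|b|}$.
\end{lem}

\begin{proof}
This is the convexity argument of Kempf and Ness. The linear form $b\mapsto(w,bw)$ on $\fb$ is $T_c$-invariant, hence zero. For a unit vector $b$, the function $s\mapsto\log(w,e^{2sb}w)$ is convex. At $s=0$ its first derivative is zero and its second derivative is $4\|bw\|^2/\|w\|^2$. The latter is positive, because $b$ is not in the Lie algebra of $T_w$. Compactness of the unit sphere of $\fb$ finishes the proof.
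\end{proof}

For $g\in G(\R)$ and $u\in\tau_k$, define a $V$-valued bivector field on $\cX$ by
\[
 \cC_{g,u}(ho)=\sum_j\cB_w(\mathbf c_j(u);gh)\,h\lambda_j\qquad(h\in H(\R)).
\]
It is $T_w(\R)$-equivariant. The map $(t,b)\mapsto t\exp(b)o$ is a diffeomorphism $\exp\fa_f\times\fb\to\cX$, since it is the normal exponential map of the totally geodesic submanifold $\cF$. Its Jacobian is $O(e^{C|b|})$. Writing $g=nm\kappa$ and using \eqref{eq:symbol} and Lemma \ref{lem:KN}, we find for fixed $g$ and $u$ that
\begin{equation}\label{eq:Cdecay}
 |\cC_{g,u}(t\exp(b)o)|\le C\exp(-ce^{c|b|}).
\end{equation}

Integration by parts on $H(\R)$ shows that $\partial$ is adjoint to $-d$. So Proposition \ref{prop:cycle} says that $\cC_{g,u}$ is divergence-free. In other words, for each $V^\vee$-valued $1$-form $\beta$, the function $\langle\cC_{g,u},d\beta\rangle$ is, up to sign, the divergence of the contraction of $\cC_{g,u}$ with $\beta$. Let $\Gamma\subset T_w(\R)$ be discrete. Cut-off functions with bounded gradient on the complete space $\Gamma\backslash\cX$ then give
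\begin{equation}\label{eq:Stokes}
 \int_{\Gamma\backslash\cX}\langle\cC_{g,u},d\beta\rangle=0
\end{equation}
for every $\Gamma$-equivariant $\beta$ such that $|\cC_{g,u}|(|\beta|+|d\beta|)$ is integrable.

\subsection{Reduction to the flat}

For $0\le s\le1$ put $\rho_s(t\exp(b)o)=t\exp(sb)o$. These maps commute with $T_w(\R)$, and $\rho_0$ is the projection onto $\cF$.

Suppose that $\disc f>0$. Push $\cC_{g,u}$ forward by $\rho_0$, integrating along the fibers. The result is the unit bivector of $\cF$ times a function $\mu\colon\cF\to V$. Apply \eqref{eq:Stokes} with $\Gamma=1$ and $\beta=\rho_0^*\beta_0$, where $\beta_0$ has compact support on $\cF$. This shows that $\mu$ is constant. Since $\mu$ is also $T(\R)$-equivariant, its value lies in $V^T=\Sym^k\fa_\C$. We define
\[
 \cW_f(g)u=\mu .
\]

\begin{prop}\label{prop:Thom}
Let $\Gamma\subset T_w(\R)$ be discrete. Let $\eta$ be a closed $\Gamma$-equivariant $V^\vee$-valued $2$-form on $\cX$ with $|\eta(t\exp(b)o)|\le Ce^{C|b|-|t|}$, where $|t|$ is measured in $\Gamma\backslash\cF$. Then the following integral converges absolutely, and
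\[
 \int_{\Gamma\backslash\cX}\langle\cC_{g,u},\eta\rangle=
 \begin{cases}\int_{\Gamma\backslash\cF}\eta[\cW_f(g)u]&\text{if }\disc f>0,\\ 0&\text{if }\disc f<0.\end{cases}
\]
\end{prop}

\begin{proof}
The homotopy formula for $(\rho_s)$ gives $\eta-\rho_0^*\eta=d\beta$ with $\beta$ equivariant under $\Gamma$. Along the normal geodesic from $to$ to $t\exp(b)o$, the derivatives of $\rho_s$ and the distortion of the metric on $V$ are $O(e^{C|b|})$. So $\rho_0^*\eta$ and $\beta$ satisfy a bound of the same shape as $\eta$. By \eqref{eq:Cdecay} all integrals converge absolutely, and \eqref{eq:Stokes} allows us to replace $\eta$ by $\rho_0^*\eta$. If $\disc f<0$, then $\cF$ is a line and $\rho_0^*\eta=0$. If $\disc f>0$, the formula follows from the definition of $\cW_f$.
\end{proof}

The next statement shows that $\cW_f$ is non-degenerate. It is proved in Appendix \ref{app:B}.

\begin{prop}\label{prop:asym}
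Let $\disc f>0$. There is a basis $\sigma_1,\sigma_2$ of $\fa_\C$ such that, for $P\in\tau_k^+$ and $t\to+\infty$,
\[
 \cW_f(t1_2)P=C_0\,t^{k+4}\,\frac{f(\varepsilon)}{|f(\varepsilon)|}\,\frac{e^{-2\pi t|f(\varepsilon)|}}{(t|f(\varepsilon)|)^{1/2}}\,\bigl(P(\sigma_1,\sigma_2)+o(1)\bigr).
\]
Here $C_0\ne0$ is an absolute constant. In particular $\cW_f(t1_2)$ is surjective for large $t$.
\end{prop}

\section{Evaluation of the Fourier coefficients}\label{sec:eval}

We prove the main formula, then the non-vanishing criterion, and finally the algebraicity of the coefficients.

\subsection{Main result}

\begin{thm}\label{thm:main}
The quaternionic cusp form $F(\eta,\xi)$ defined by \eqref{eq:F} has the properties {\rm(1)}, {\rm(2)} and {\rm(3)} of Theorem \ref{thm:intro}, with $C_1=2C_0$.
\end{thm}

\begin{proof}
Assertion (3) follows from Proposition \ref{prop:lift}, because the $7$-dimensional representation of $G_2(\C)$ restricts to $1\oplus\mathrm{std}\oplus\mathrm{std}^\vee$ on $\SL_3(\C)$.

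Let $\disc f\ne0$. Since $Z\subset N$, (M2) shows that the $\psi_f$-coefficient of $\theta(\cdot)$ along $N$ is $\sum_{w\in\Omega_f(\Q)}\theta(\cdot)_w$. By Lemma \ref{lem:sph} and (M3),
\[
 F_f(g)(u)=\int_{[H]}\sum_{w\in\Omega_f(\Q)}\widehat\xi(w\cdot h_\fin)\sum_j\cB_w(\mathbf c_j(u);gh_\infty)\,\eta(\lambda_j)(h)\,dh .
\]
Unfolding gives a finite sum over the orbits of pairs $(w,h)$, as in \eqref{eq:I}. The term of $(w,h)$ is $\widehat\xi(w\cdot h)$ times an integral over $\Gamma_{w,h}\backslash H(\R)$. Translate the variable on the left by $h_w$, which replaces $\cB_w$ by $\cB_{w_f}$. The integral becomes
\[
 \int_{h_w^{-1}\Gamma_{w,h}h_w\backslash\cX}\langle\cC_{g,u},\,h_w^*(\eta|_{\cX\times\{h\}})\rangle ,
\]
where $h_w^*$ acts on the coefficients as well. By \eqref{eq:decay}, Proposition \ref{prop:Thom} applies. It justifies the unfolding and gives the formula in (1). The surjectivity is part of Proposition \ref{prop:asym}.

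For (2), put $m=t1_2$ in \eqref{eq:Pol}, so that $\alpha=tf(\varepsilon)$. We have $K_1(2\pi r)\sim e^{-2\pi r}/(2\sqrt r)$ as $r\to\infty$. Comparison with (1) and Proposition \ref{prop:asym} gives $a_F(f)=2C_0I_f(\eta,\xi)$.
\end{proof}

\begin{rem}
The map $\xi\mapsto F(\eta,\xi)$ is $G(\A_\fin)$-equivariant. So the theorem computes $F_f$ on all of $G(\A)$: at $g_\infty g_\fin$ one replaces $\xi$ by $g_\fin\xi$.
\end{rem}

\subsection{Non-vanishing}

\begin{thm}\label{thm:nonzero}
Let $\pi$ be a cuspidal representation of $H(\A)$ which has cohomology with coefficients in $V^\vee$. Suppose that $L(s,\pi_p)$ is finite at $s=0$ for some prime $p$; this holds if $\pi\not\cong\pi^\vee$. Then there are $\eta$ belonging to $\pi$ and $\xi$, with $\widehat\xi$ integer-valued, such that $I_f(\eta,\xi)\ne0$ for $f=x_1(x_1+x_2)x_2$. In particular $F(\eta,\xi)\ne0$.
\end{thm}

\begin{proof}
If $\pi_p$ is unramified and $L(s,\pi_p)$ has a pole at $0$, then its Satake parameter in $\SL_3(\C)$ has the eigenvalue $1$. Hence $\pi_p\cong\pi_p^\vee$. By strong multiplicity one, the hypothesis therefore holds if $\pi\not\cong\pi^\vee$.

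Embed $\GL_2$ in $H$ by $g\mapsto\operatorname{diag}(g,1)$. The vector $\mu=\operatorname{diag}(1,1,-2)^k\in V$ is non-zero and fixed by $\GL_2$. The space $\operatorname{Hom}_{\SO(3)}(\bigwedge^2\fs\otimes V,\pi_\infty)$ is a line \cite[Lemme 3.14]{Clo90}. After fixing a generator, each $\varphi\in\pi_\fin$ gives a form $\eta_\varphi$.

Suppose that $\varphi$ is fixed by $K_0(p)\subset\GL_2(\widehat\Z)$. Then $\eta_\varphi[\mu]$ restricts to a closed, rapidly decreasing $2$-form on
\[
 \Gamma_0(p)\backslash\GL_2(\R)^+/\SO(2)=Y_0(p)\times\R_{>0}.
\]
Integration over $\R_{>0}$ gives a closed, rapidly decreasing $1$-form $\omega_\varphi$ on the modular curve $Y_0(p)$. It defines a class in $H^1_c(Y_0(p),\C)$, and
\begin{equation}\label{eq:flat}
 \int_{\cF\times\{1\}}\eta_\varphi[\mu]=\pm\int_0^{i\infty}\omega_\varphi .
\end{equation}
The map $\varphi\mapsto\omega_\varphi$ commutes with the Hecke operators $T_q$ of $\GL_2$ for $q\ne p$.

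\emph{Step 1: pairing with an Eisenstein series.} Let $\mathcal E(z)=E_2(z)-pE_2(pz)$, and let $\mathbf e$ be the corresponding automorphic form on $\PGL_2(\A)$. We claim that $\int_{Y_0(p)}\omega_\varphi\wedge\mathcal E\,dz\ne0$ for some $\varphi$.

We use two archimedean facts from \cite{HN}, with the parameters $l_3=2k+2$, $l_2=1$ and $m=k+2$ of that paper. Let $\phi_\infty$ be a vector of $\SO(2)$-weight $-2$ in the minimal $\SO(3)$-type of $\pi_\infty$, and put $\phi=\phi_\infty\otimes\varphi$.
\begin{itemize}
\item[(a)] The $3$-form $\eta_\varphi[\mu]\wedge\mathcal E\,dz$ is a non-zero constant times $\phi(g)\mathbf e(g)\,dg$. This is the computation in the proof of \cite[Proposition 6.3]{HN}. It is pointwise and does not use cuspidality on $\GL_2$. Both binomial coefficients in it equal $1$.
\item[(b)] The archimedean Rankin--Selberg integral of the Whittaker functions of $\phi_\infty$ and $\mathbf e$ is a non-zero constant times $L(s,\pi_\infty\times D_2)$, where $D_2$ is the discrete series of weight $2$. See \cite{HIM22} and the proof of \cite[Theorem 7.2]{HN}. This factor is finite and non-zero at $s=\frac12$.
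\end{itemize}
By (a) it suffices to make the entire function
\[
 \mathcal Z(s)=\int_{[\GL_2]}\phi(g)\mathbf e(g)|\det g|^{s-1/2}\,dg
\]
non-zero at $s=\frac12$. For $\operatorname{Re}s$ large it unfolds to a product of local integrals. This uses only the cuspidality of $\phi$.

For $q\ne p$ take $\varphi_q$ to be the essential vector. It is fixed by $\GL_2(\Z_q)$, and its local integral is $L(s+\frac12,\pi_q)L(s-\frac12,\pi_q)$ \cite{JPSS81,Jac12}. At $p$, the restrictions to $\GL_2(\Q_p)$ of the Whittaker functions of $\pi_p$ include all smooth $\psi$-equivariant functions with compact support modulo the upper unipotent subgroup $N_2$ \cite{GK75}. Choose the one which is supported on $N_2K_0(p)_p$ and equals $1$ on $K_0(p)_p$. After averaging, it comes from a $K_0(p)_p$-fixed vector $\varphi_p$. The local integral is then a non-zero constant, because the first Fourier coefficient of $\mathcal E$ is non-zero. By (b), $\mathcal Z(\frac12)$ is a non-zero multiple of
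\[
 L^{p,\infty}(1,\pi)\,L^{p,\infty}(0,\pi).
\]
The values $L(1,\pi)$ and $L(0,\pi)$ are non-zero by \cite{JS76} and the functional equation. As $\pi$ has trivial central character, $L(s,\pi_\infty)=\Gamma_\C(s+k+1)\Gamma_\R(s+1)$, which is finite at $0$ and $1$. The factor $L(s,\pi_p)$ is finite at $1$ because $\pi_p$ is unitary and generic, and at $0$ by hypothesis. The claim follows.

\emph{Step 2: the integral over one flat.} We use the argument of Manin and Drinfeld. There is an exact sequence
\[
 0\to\C\delta\to H^1_c(Y_0(p),\C)\to H^1(X_0(p),\C)\to0,
\]
where $\delta$ is the differential of a function equal to $1$ near the cusp $\infty$ and to $0$ near the cusp $0$. Fix $q\ne p$, and let $\chi$ be the characteristic polynomial of $T_q$ on $H^1(X_0(p),\C)$. Then $\chi(1+q)\ne0$, while $T_q\mathcal E=(1+q)\mathcal E$. Replace $\varphi$ by $\chi(T_q)\varphi$. Since $T_q$ is self-adjoint, the pairing of $\omega_\varphi$ with $\mathcal E\,dz$ is still non-zero. The class of $\omega_\varphi$ is now a multiple of $\delta$, and so a non-zero multiple. As $\int_0^{i\infty}\delta=1$, the integral \eqref{eq:flat} is non-zero.

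\emph{Step 3: the choice of $\xi$.} Let $U=\prod U_q$ be generated by $K_0(p)$ and a principal congruence subgroup of $H(\widehat\Z)$ which fixes $\varphi$. Then $U\supset T(\widehat\Z)$. For our $f$ the point $w_f$ is rational.

If $q$ is odd, the integral points of $\Omega_f(\Q_q)$ are primitive and form the single orbit $w_f\cdot H(\Z_q)$. Indeed, $f$ represents a unit, and a matrix over $\Z_q$ with three distinct eigenvalues in the residue field is diagonalizable over $\Z_q$. For odd $q$ with $U_q=H(\Z_q)$ we take $\xi_q$ to be spherical. At each of the other primes, the characteristic function of $w_f\cdot U_q$ on the closed subset $\Omega_f(\Q_q)$ extends to an integer-valued element of $C_c^\infty(\Omega(\Q_q))$. Lift it to $\Pi_q$ by (M3) and average over $U_q$.

The resulting $\xi$ is $U$-fixed, and $\widehat\xi$ restricts on $\Omega_f(\A_\fin)$ to the characteristic function of $w_f\cdot U$. Since $T(\A_\fin)=T(\Q)T(\widehat\Z)$, only the pair $(w_f,1)$ contributes to \eqref{eq:I}. Its stabilizer has order $4$. Hence $I_f(\eta_\varphi,\xi)(\mu)$ is one quarter of \eqref{eq:flat}, which is non-zero. A multiple of $\widehat\xi$ is integer-valued. Finally $F\ne0$ by Theorem \ref{thm:main}.
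\end{proof}

\begin{rem}
The hypothesis also holds for the adjoint lift of a non-CM newform of weight $k+2$ which is in the discrete series at some prime. We do not decide what happens for the remaining self-dual $\pi$. The non-zero coefficient that we exhibit belongs to the split cubic algebra, and we make no assertion about a given cubic field.
\end{rem}

\subsection{Algebraicity}

\begin{cor}\label{cor:alg}
Let $\eta$ belong to $\pi$. Suppose that its cohomology class is defined over a number field $E$ and that $\widehat\xi$ is integer-valued. Then, for rational $\mu\in\Sym^k\fa$, the number $I_f(\eta,\xi)(\mu)$ lies in the compositum of $E$ and the splitting field of $f$. If $k=0$, the numbers $I_f(\eta,\xi)$ lie in $E$ and have bounded denominators.

In particular, if $k=0$ and $\pi$ is as in Theorem \ref{thm:nonzero}, there is a non-zero cusp form of weight one on $G_2$ with standard $L$-function $\zeta^S(s)L^S(s,\pi)L^S(s,\pi^\vee)$ whose coefficients $a_F(f)$ are integers in the field of rationality of $\pi$.
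\end{cor}

\begin{proof}
Shrinking $U$ multiplies every $I_f$ by the same index, so we may assume that $U$ is neat. Rapidly decreasing forms compute cohomology with compact supports \cite[Section 5]{Bor81}. So $\eta$ defines a Hecke eigenclass $\eta_c\in H^2_c(\cY_U,V^\vee)$. The Hecke eigenvalues of $\pi$ do not occur in the boundary cohomology, by \cite{JS81}; see \cite[Section 3.5]{Clo90}. Hence $H^2_c\to H^2$ is injective on this eigenspace, and $\eta_c$ is defined over $E$.

Each integral in \eqref{eq:I} is the pairing of $\eta_c$ with a properly immersed oriented surface carrying the section $h_w\mu$. By Section \ref{sec:flats}, $h_w$ can be chosen over the splitting field of $f$. This proves the first assertion. For $k=0$ the surfaces are integral Borel--Moore cycles, and a fixed multiple of $\eta_c$ is integral. This proves the second.

The $\pi$-part of the cohomology is spanned by classes defined over the field of rationality of $\pi$ \cite[Section 3.5]{Clo90}. So $\eta$ in Theorem \ref{thm:nonzero} may be chosen rational over that field. A suitable multiple of $C_1^{-1}F(\eta,\xi)$ then has the required properties.
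\end{proof}

\appendix

\section{The spherical coefficient of the minimal representation}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem:sph}]
By the uniqueness in (M3), there are functions $\cB'_w$ on $\widetilde G(\R)$ with $\theta(\xi^0\otimes\xi)_w(g)=\cB_w'(g)\widehat\xi(w)$. Left invariance of $\theta$ and the product formula give
\[
 \cB'_w(\gamma g)=\nu(\gamma)^2\cB'_{w\cdot\gamma}(g)\qquad(\gamma\in\widetilde M(\Q)).
\]
The stabilizer of $w$ in $\widetilde M$ is isomorphic to a parabolic subgroup of $\PGL_6$, so its rational points are dense in its real points. Moreover $\SO(6)\subset\widetilde K$ is transitive on each sphere in $\Omega(\R)$. Hence there is one function $\Phi$ on $\R_{>0}$ with $\cB'_w(m)=\nu(m)^2\Phi(\|w\cdot m\|)$ for all $w\in\Omega(\Q)$ and $m\in\widetilde M(\R)$.

Let $\alpha$ be the simple root outside $\widetilde M$, let $\beta$ be the highest root, and let $w$ be the basis vector of weight $\alpha$. Then $\cB'_w$ transforms by $e^{2\pi ix}$ under the root subgroup of $\alpha$, and it is left invariant under the other positive root subgroups. On the positive part of the split torus it equals $\beta(t)^2\Phi(\alpha(t))$.

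Give the roots squared length $2$. Then $\langle\beta,\alpha\rangle=\langle\rho,\alpha\rangle=1$, $\langle\rho,\beta\rangle=11$, $\langle\varpi_4,\varpi_4\rangle=6$ and $\langle\rho,\varpi_4\rangle=21$. Put $\mathcal D=r\,d/dr$. In Iwasawa coordinates the Casimir operator acts on $\Phi$ as
\[
 \langle2\beta,2\beta-2\rho\rangle+2\langle2\beta-\rho,\alpha\rangle\mathcal D+2\mathcal D^2-8\pi^2r^2=-36+2(\mathcal D^2+\mathcal D-4\pi^2r^2).
\]
By (M1) its eigenvalue is $|\rho-\varpi_4|^2-|\rho|^2=-36$. So $(\mathcal D^2+\mathcal D-4\pi^2r^2)\Phi=0$, and the solutions are spanned by $e^{\pm2\pi r}/r$. Moderate growth leaves only $e^{-2\pi r}/r$. Finally $\Phi\ne0$ by (M2), because $\xi^0$ generates $\Pi_\infty$.
\end{proof}

\section{Asymptotics of $\cW_f$}\label{app:B}

\begin{proof}[Proof of Proposition \ref{prop:asym}]
Let $w=w_f$ and $z_j=l_j^{\mathrm t}\varepsilon$. Then $f(\varepsilon)=z_1z_2z_3$ and $\|w\|=|f(\varepsilon)|$. Put $\zeta_j=z_j/\bar z_j$ and $s_{ij}=\det(l_i,l_j)/(|l_i||l_j|)$. Our ordering of the factors gives $s:=s_{12}s_{13}s_{23}>0$.

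We first compute the symbols $\sigma_i=\sum_ja_j\,\sigma_w(Y_i(a_j))$ of the matrices $Q_i$. Let $a=(a_{ij})\in\fs$. The vectors $l_j\otimes e_j$ are orthogonal, and $Y_2(a)\equiv2y(a)$ modulo $\operatorname{Lie}(\widetilde K)_\C$. Hence
\begin{align*}
 \sigma_w(Y_1(a))&=-2\pi\frac{(w,Y_1(a)w)}{\|w\|}=-2\pi|f(\varepsilon)|\sum_ja_{jj}\zeta_j,\\
 \sigma_w(Y_2(a))&=4\pi i\,(w,y(a))=4\pi i\,f(\varepsilon)\sum_ja_{jj}\zeta_j^{-1}.
\end{align*}
So $\sigma_1$ and $\sigma_2$ lie in $\fa_\C$. By Vandermonde's formula, the matrix with rows $(1,\zeta_j,\zeta_j^{-1})$ has determinant $(2i)^3s$. In an oriented orthonormal basis of $\fa$ we therefore have
\begin{equation}\label{eq:det}
 \det(\sigma_1,\sigma_2)=C'|f(\varepsilon)|f(\varepsilon)\,s
\end{equation}
with an absolute constant $C'\ne0$. In particular $\sigma_1,\sigma_2$ form a basis of $\fa_\C$.

Next we compute the Hessian in Lemma \ref{lem:KN}. Write $b=\sum_{i<j}b_{ij}(E_{ij}+E_{ji})/\sqrt2$. The six vectors $E_{ij}w$ have distinct weights under $T$, so they are orthogonal. The norm of each of $E_{ij}w$ and $E_{ji}w$ is $|s_{ij}|\,\|w\|$. Hence
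\begin{equation}\label{eq:Hess}
 \|w\cdot\exp b\|=\|w\|\Bigl(1+\sum_{i<j}s_{ij}^2b_{ij}^2+O(|b|^3)\Bigr).
\end{equation}

The element $t1_2\in M$ acts on $W$ by $t$, and $\nu(t1_2)=t^2$. By the definition of $\cW_f$,
\[
 \cW_f(t1_2)P=t^4\int_\fb\sum_j\cB_{tw\cdot\exp b}(\mathbf c_j(P);1)\,L_b(\lambda_j)\,db .
\]
Here $L_b\colon\bigwedge^2\fs\otimes V\to V$ combines the Jacobian, the differential of $\rho_0$ and the action of $\exp b$ on $V$. It is smooth in $b$ and of size $O(e^{C|b|})$, and $L_0$ takes the component along the unit bivector of $\fa$.

The element $\mathbf c(P)$ is homogeneous of degree $k+2$ in the $Y_i(a_j)$. By \eqref{eq:c}, its symbol at $w$ is $(\sigma_1\wedge\sigma_2)\otimes\pr P(\sigma_1,\sigma_2)$. By \eqref{eq:symbol} and Lemma \ref{lem:KN}, Laplace's method applies at $b=0$. By \eqref{eq:Hess}, the Gaussian integral equals $(2t\|w\|)^{-3/2}s^{-1}$. Thus
\[
 \cW_f(t1_2)P=t^4\cdot\frac{e^{-2\pi t\|w\|}}{t\|w\|}\cdot\frac{t^{k+2}\det(\sigma_1,\sigma_2)}{(2t\|w\|)^{3/2}\,s}\,\bigl(P(\sigma_1,\sigma_2)+o(1)\bigr).
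\]
By \eqref{eq:det} the factor $s$ cancels, and we obtain the proposition with $C_0=2^{-3/2}C'$.
\end{proof}

\end{document}
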